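\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{Var}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title[Optimal regularity in arithmetic delocalization]{Optimal regularity in sharp arithmetic delocalization for quasiperiodic operators}
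\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how much regularity the sharp arithmetic Gordon theorem requires. For every sampling function with finite Lyapunov exponent $L$ and almost every phase, there are no eigenvalues with $L(E)<\gamma\beta(\alpha)$. Here $\gamma$ is a H\"older exponent in measure, which is at least $1$ for all potentials of semi-bounded variation. Both this threshold and the size of the exceptional sets allowed in the definition of $\gamma$ are optimal. In fact, for every irrational frequency and every $\gamma\in[0,\infty]$, a prevalent $C^\gamma$ potential has its transition to Anderson localization exactly at $L(E)=\min(\gamma,1)\beta(\alpha)$. In particular, the condition $L(E)<\beta(\alpha)$ is not universal.
\end{abstract}
\maketitle

\section{Introduction and the main results}
A one-dimensional Schr\"odinger operator has no eigenvalues if, on arbitrarily large scales, its potential repeats accurately enough on three adjacent blocks around the origin. This observation of Gordon \cite{Gor} has been, since \cite{AS}, a basic source of singular continuous spectrum for the quasiperiodic operators
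\begin{equation}\label{eq_H}
(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+f(x+n\alpha)\psi(n)
\end{equation}
on $\ell^2(\Z)$, where $x\in\T=\R/\Z$ and $\alpha\in\R\setminus\Q$. The accuracy of the repetitions depends on the arithmetic of $\alpha$ and on the regularity of $f$. This paper concerns the second dependence.

Throughout, $f\colon\T\to\R$ is measurable and
\begin{equation}\label{eq_log}
\int_\T\log(1+|f(x)|)\,dx<\infty .
\end{equation}
This is the condition for finiteness of the Lyapunov exponent
$$
L(E):=\lim_{n\to\infty}\frac1n\int_\T\log\|S_n^E(x)\|\,dx,\qquad
S^E_n(x):=\prod_{j=n-1}^{0}\begin{pmatrix}E-f(x+j\alpha)&-1\\1&0\end{pmatrix}.
$$
With $q_k$ the continued fraction denominators of $\alpha$, put
$$
\beta(\alpha):=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}\in[0,\infty].
$$

For Lipschitz $f$, the argument of Avila, You and Zhou \cite{AYZ} excludes eigenvalues with $L(E)<\beta(\alpha)$. The opposite inequality gives pure point spectrum for almost every $x$ in the almost Mathieu and Maryland models \cite{AYZ,JL1,JL2}, and for several classes of analytic \cite{GJ,Han} and monotone \cite{JK2,JLS} potentials. For $\gamma$-H\"older $f$, absence of eigenvalues is known only when $L(E)<\gamma\beta(\alpha)$; see \cite{JKocic} and \cite[Corollary 1.2]{Liu}. On the other hand, Jitomirskaya and Kachkovskiy \cite{JK} reached the full range $L(E)<\beta(\alpha)$, for almost every $x$, without any continuity. They assume that $f$ has \emph{semi-bounded variation}, meaning that its truncation at height $B\ge1$ has variation $O(B)$. They also suggest that the condition $L(E)<\beta(\alpha)$ is universal for the operators \eqref{eq_H}; see also the discussion in \cite[Section 1]{JLS}.

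We find the extent of this universality. Let
$$
\fm_f(\delta,\eta):=\bigl|\{x\in\T\colon |f(x+\delta)-f(x)|>\eta\}\bigr|,
$$
and define the \emph{H\"older exponent in measure} and the \emph{repetition exponent} by
\begin{align}
\gamma(f)&:=\sup\Bigl\{\gamma>0\colon\ \fm_f(\delta,\delta^\gamma)=o\Bigl(\frac1{\log(1/\delta)}\Bigr)\text{ as }\delta\downarrow0\Bigr\},\label{eq_gamma}\\
\beta(f,\alpha)&:=\sup\Bigl\{b>0\colon\ \liminf_{\N\ni q\to\infty}q\,\fm_f(q\alpha,e^{-bq})<\frac12\Bigr\}.\notag
\end{align}
We use the conventions $\sup\varnothing=0$ and $0\cdot\infty=0$. Our first result has no hypothesis other than \eqref{eq_log}.

\begin{theorem}\label{th_deloc}
Let $f$ satisfy \eqref{eq_log}. For almost every $x$, the operator $H(x)$ has no eigenvalues in $\{E\colon L(E)<\beta(f,\alpha)\}$, and its spectral measures are purely singular continuous on $\{E\colon 0<L(E)<\beta(f,\alpha)\}$. Moreover,
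$$
\beta(f,\alpha)\ge\gamma(f)\beta(\alpha).
$$
\end{theorem}

\begin{cor}\label{cor_besov}
Let $f$ satisfy \eqref{eq_log}, and let $C,s,\gamma>0$. Suppose that for every $B\ge1$ there is a function $f_B$, equal to $f$ on $\{|f|\le B\}$, such that
$$
\Bigl(\int_\T|f_B(x+\delta)-f_B(x)|^s\,dx\Bigr)^{1/s}\le CB^C\delta^\gamma,\qquad 0<\delta<1.
$$
Then $\gamma(f)\ge\gamma$. In particular, if one can choose $f_B$ with $\var f_B\le CB^C$, then for almost every $x$ there are no eigenvalues with $L(E)<\beta(\alpha)$.
\end{cor}

The main theorem of \cite{JK} is the case $\var f_B=O(B)$. The class $\gamma(f)\ge1$ also contains functions all of whose truncations have infinite variation, such as $x^{-1}\sin(1/x)$ on $(0,1]$. The Maryland model shows that ``almost every $x$'' cannot be replaced by ``every $x$'' \cite{JL1}.

The proof of Theorem \ref{th_deloc} is short, and most of the paper is devoted to a converse. Say that $H(x)$ is \emph{localized} on a Borel set if its spectral measures are pure point on this set and the corresponding eigenfunctions decay exponentially. Let $C^\gamma(\T)$, $0\le\gamma\le\infty$, be the usual H\"older scale, with $C^0$ the continuous functions.

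\begin{theorem}\label{th_transition}
Let $\alpha\in\R\setminus\Q$, $\gamma\in[0,\infty]$, and $b_\gamma:=\min(\gamma,1)\beta(\alpha)$. There is a compactly supported probability measure $\mu$ on $C^\gamma(\T)$ with the following property. For every $f_0$ satisfying \eqref{eq_log}, for $\mu$-almost every $g$, and for almost every $x$, the operator \eqref{eq_H} with $f=f_0+g$
\begin{enumerate}
\item is localized on $\{E\colon L(E)>b_\gamma\}$, with eigenfunctions decaying at rate at least $L(E)-b_\gamma$;
\item has no eigenvalues in $\{E\colon L(E)<b_\gamma\}$, provided $\gamma(f_0)\ge\min(\gamma,1)$.
\end{enumerate}
In particular, both conclusions hold for a prevalent $f\in C^\gamma(\T)$, in the sense of \cite{HSY}.
\end{theorem}

The same proof applies to a familiar random function.

\begin{theorem}\label{th_brown}
Let $f$ be a nonzero multiple of the Brownian bridge on $[0,1]$. Almost surely, for almost every $x$, the operator $H(x)$ is localized on $\{L>\beta(\alpha)/2\}$ and has no eigenvalues in $\{L<\beta(\alpha)/2\}$.
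\end{theorem}

To refute universality, one also needs spectrum in the region $b_\gamma<L<\beta(\alpha)$. The next theorem shows that the whole spectrum can lie there.

\begin{theorem}\label{th_examples}
Let $\alpha\in\R\setminus\Q$, $\lambda>1$, and $\ep>0$. In each of the two cases below there is a continuous $f$, with the stated additional properties, such that $|L(E)-\log\lambda|<\ep$ on the spectrum and $H(x)$ is localized on $\R$ for almost every $x$.
\begin{enumerate}
\item If $0\le\gamma<1$ and $\log\lambda>\gamma\beta(\alpha)$, one can have $\|f-2\lambda\cos2\pi(\cdot)\|_{C^\gamma}<\ep$.
\item If $0<\beta(\alpha)<\infty$, one can have $f$ differentiable almost everywhere, with
$$
\fm_f(\delta,\delta^\gamma)=O\Bigl(\frac1{\log(1/\delta)}\Bigr)\quad\text{for every }\gamma<1 .
$$
\end{enumerate}
\end{theorem}

By (1), the factor $\gamma$ in the H\"older Gordon theorem cannot be improved for any $\gamma<1$ and any $\alpha$ with $0<\beta(\alpha)<\infty$. The case $\gamma=0$ gives localization for almost every phase at every irrational frequency, even when $\beta(\alpha)=\infty$. By (2), Theorem \ref{th_deloc} becomes false if $o$ is replaced by $O$ in \eqref{eq_gamma}, and differentiability almost everywhere is no substitute for bounded variation. We make no claim about the critical set $\{L=b_\gamma\}$, or about localization for general analytic $f$.

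The closest earlier localization results are the following. Damanik and Gorodetski \cite{DG} constructed, for every frequency, continuous $f$ with pure point spectrum for \emph{some} phases. Random variations of the sampling function were used by Chan \cite{Chan}, Chulaevsky \cite{Chu}, and Chulaevsky and Sodin \cite{CS} to prove localization at large coupling under Diophantine conditions. Our series \eqref{eq_series} is a ``randelette'' expansion in the sense of \cite{Chu}. To reach the exact threshold we argue nonperturbatively. As in \cite{JK2}, determinants are bounded below through eigenvalue counting and the Thouless formula. The counting is done here by a higher rank Minami estimate \cite{Min,CGK,HK}, which we carry to all scales with the maximal ergodic inequality.

\section{Some preliminaries: rotations, determinants, and eigenvalue counting}

\subsection{Continued fractions} Write $\|y\|=\dist(y,\Z)$. We will use the standard bounds
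\begin{equation}\label{eq_cf}
\frac1{2q_{k+1}}<\|q_k\alpha\|<\frac1{q_{k+1}},\qquad \|n\alpha\|>\frac1{2q_k}\quad\text{for }0<|n|<q_k .
\end{equation}
Any $q_k$ consecutive points of an orbit meet every closed arc of length $3/q_k$. Since $q_{k+2}\ge2q_k$, we also have $\sum_{q_k>Q}q_k^{-1}\le4/Q$.

\subsection{Transfer matrices and determinants} Fix $x$ and $E$, and let $V(n)=f(x+n\alpha)$. For $m\le n$, put $M_{n,m}:=S^E_{n-m}(x+m\alpha)$. If $H\psi=E\psi$ and $\Psi(n):=(\psi(n),\psi(n-1))^T$, then $\Psi(n)=M_{n,m}\Psi(m)$.

For an interval of integers $I=[a,c]$, let $H_I$ be the restriction of $H(x)$ to $I$, let $\sigma_I$ be its spectrum, and let $P_I:=\det(E-H_I)$, with $P_\varnothing=1$. Then $P_I$ is the upper left entry of $M_{c+1,a}$, and
\begin{equation}\label{eq_poisson}
P_I\,\psi(n)=P_{[n+1,c]}\,\psi(a-1)+P_{[a,n-1]}\,\psi(c+1),\qquad n\in I.
\end{equation}
The quotient $P_{[a,n-1]}P_{[n+1,c]}/P_I$ is a diagonal entry of $(E-H_I)^{-1}$. Hence, whenever the denominators are nonzero,
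\begin{equation}\label{eq_poisson2}
|\psi(n)|\le\frac1{\dist(E,\sigma_I)}\left(\frac{|\psi(a-1)|}{|P_{[a,n-1]}|}+\frac{|\psi(c+1)|}{|P_{[n+1,c]}|}\right).
\end{equation}

\subsection{Eigenvalue counting} The letter $\Lambda$ will denote either an interval or a disjoint union $I\sqcup J$ of two intervals. In the latter case $H_\Lambda:=H_I\oplus H_J$. Counting with multiplicity, define the maximal cluster size
$$
\cN(\Lambda,\eta):=\max_{E\in\R}\#\{\text{eigenvalues of $H_\Lambda$ in }[E-\eta,E+\eta]\}.
$$
Cutting an interval in two changes the number of eigenvalues in a half-line by at most $1$, and so changes the number in an energy interval by at most $2$.

We need the following facts, valid under \eqref{eq_log}; see \cite{PF}. For almost every $x$, the eigenvalue distributions of $H_{[0,N)}$ and $H_{[-N,0)}$ converge weakly to the density of states measure $\nu$. This measure has no atoms and satisfies the Thouless formula
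\begin{equation}\label{eq_thouless}
L(E)=\int\log|E-E'|\,d\nu(E'),\qquad E\in\R.
\end{equation}
For almost every $x$, there is no absolutely continuous spectrum on $\{L>0\}$ (the Ishii--Pastur theorem).

If $h$ is Lipschitz and constant outside a compact set, one cut changes $\tr h(H_I)$ by at most $\var h$. Therefore, for almost every $x$ and every such $h$,
\begin{equation}\label{eq_dos}
\tr h(H_I)=|I|\int h\,d\nu+o(N),\quad\text{uniformly in intervals }I\subset[-N,N].
\end{equation}

\section{An upper bound without regularity and proof of Theorem \ref{th_deloc}}

In \cite{JK}, transfer matrices are controlled through a bound that is uniform in the phase. Gordon's argument only needs uniformity along one orbit, up to an error $o(N)$, and this holds for every $f$. The next lemma is a variant of the classical upper bounds in \cite{CrS,Fur}. Its exceptional set does not depend on $E$.

\begin{lemma}\label{lemma_upper}
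Let $f$ satisfy \eqref{eq_log}. For almost every $x$ and every $E\in\R$,
$$
\log\|M_{n,m}\|\le L(E)(n-m)+o(N),\quad\text{uniformly in }-N\le m\le n\le N.
$$
\end{lemma}
\begin{proof}
For $\ell\in\N$ and a bounded open interval $\Delta$ with rational endpoints, let $h_{\ell,\Delta}(x):=\sup_{E\in\Delta}\log\|S^E_\ell(x)\|$. These countably many functions are nonnegative and integrable. Apply Birkhoff's theorem in both directions. For almost every $x$, each such function $h$ satisfies
$$
\sum_{j=m}^{n-1}h(x+j\alpha)=(n-m)\int_\T h+o(N),\quad\text{uniformly in }-N\le m\le n\le N.
$$
In particular, $\max_{|j|\le N}h(x+j\alpha)=o(N)$.

Given $E$ and $\ep>0$, choose $\ell$ and then, by dominated convergence, $\Delta\ni E$ such that $\int h_{\ell,\Delta}\le\ell(L(E)+\ep)$. Cut $[m,n)$ at the points of one residue class modulo $\ell$. This leaves blocks of length $\ell$ and fewer than $2\ell$ other sites. Averaging over the residue class gives
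$$
\log\|M_{n,m}\|\le\frac1\ell\sum_{j=m}^{n-1}h_{\ell,\Delta}(x+j\alpha)+2\ell\max_{|j|\le N}h_{1,\Delta}(x+j\alpha).
$$
The right hand side is at most $(L(E)+\ep)(n-m)+o(N)$, and $\ep$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_deloc}]
Let $0<b<\beta(f,\alpha)$. Let $X_q$ be the set of $x$ such that
$$
|V(n+q)-V(n)|\le e^{-bq}\quad\text{for }-q\le n<q .
$$
Since $|X_q|\ge1-2q\,\fm_f(q\alpha,e^{-bq})$, we have $\limsup|X_q|>0$. Hence the set $X$ of phases that lie in infinitely many $X_q$ and satisfy Lemma \ref{lemma_upper} has positive measure.

Fix $x\in X$, and suppose that $H\psi=E\psi$ with $\psi\in\ell^2(\Z)$ and $L(E)<b$. We follow the sharp Gordon argument of \cite{AYZ} and \cite[Proposition 2.2]{JK}. Let $q\to\infty$ with $x\in X_q$, and put $M=M_{q,0}$, $M_+=M_{2q,q}$, $M_-=M_{0,-q}$. By telescoping and Lemma \ref{lemma_upper},
$$
\|M_\pm^{-1}-M^{-1}\|=\|M_\pm-M\|\le qe^{-bq}e^{L(E)q+o(q)}\to0,
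$$
where the equality holds for any two matrices in $\mathrm{SL}(2,\R)$. Let $v=\Psi(0)$. Then $Mv=\Psi(q)$, $M^{-1}v=\Psi(-q)+o(1)$, and $M^2v=\Psi(2q)+o(1)$ all tend to zero. By the Cayley--Hamilton theorem,
$$
(\tr M)v=Mv+M^{-1}v,\qquad v=(\tr M)Mv-M^2v .
$$
If $v\ne0$, the first identity gives $\tr M\to0$, and the second then gives a contradiction. So $\psi=0$.

The operators $H(x+n\alpha)$ are unitarily equivalent, and $\bigcup_n(X+n\alpha)$ has full measure by ergodicity (this step is standard, cf.\ \cite{Dam}). Letting $b\uparrow\beta(f,\alpha)$ along a sequence proves absence of eigenvalues. Singular continuity follows from the Ishii--Pastur theorem.

Finally, let $0<\gamma<\gamma(f)$ and $0<\beta<\beta(\alpha)$. For infinitely many $k$ we have $\delta_k:=\|q_k\alpha\|\le e^{-\beta q_k}$. Along these $k$,
$$
\fm_f(q_k\alpha,e^{-\gamma\beta q_k})\le\fm_f(\delta_k,\delta_k^\gamma)=o(1/q_k).
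$$
Thus $\beta(f,\alpha)\ge\gamma\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_besov}]
Let $0<\gamma'<\gamma$, and take $B=\delta^{-\ep}$ with $0<C\ep<\gamma-\gamma'$. By Chebyshev's inequality,
$$
\fm_f(\delta,\delta^{\gamma'})\le2\,|\{|f|>B\}|+(C\delta^{\gamma-\gamma'-C\ep})^s .
$$
The first term is $o(1/\log B)$ by \eqref{eq_log}, so $\gamma(f)\ge\gamma'$. For the last claim, use $\int|f_B(x+\delta)-f_B(x)|\,dx\le\delta\var f_B$.
\end{proof}

\section{Eigenvalue estimates for random sampling functions}

In this section we state a localization criterion, which will give all the remaining theorems, and prove the probabilistic estimates behind it.

\subsection{An abstract localization theorem}
Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi\ge0$ and $\sum_{j\in\Z}\varphi(y-j)=1$. For $p\ge1$ and $0\le j<2^p$, let $\varphi_{p,j}$ be the $1$-periodization of $\varphi(2^px-j)$. For each $p$ these functions form a partition of unity on $\T$. Each vanishes outside an arc of length $2^{1-p}$, and at most two are nonzero at any point.

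A \emph{random sampling function} is a jointly measurable function $f=f_\omega(x)$ on $\Omega\times\T$, where $\Omega$ is a probability space and each $f_\omega$ satisfies \eqref{eq_log}. The symbols $\PP$ and $\EE$ refer to the product measure on $\Omega\times\T$. We say that $f$ is \emph{$a$-diffuse along} a function $h$ if $f=\xi h+\tilde f$, where the real random variable $\xi$ is independent of $\tilde f$ and has a density bounded by $1/a$. Consider the following conditions, in which $b>0$ and $0\le\theta<1$.

\begin{itemize}
\item[(A)] There are $a_p\in(0,1]$ with $\sum_p2^{-p}\log(1/a_p)<\infty$ such that $f$ is $a_p$-diffuse along $\varphi_{p,j}$ for all $p$ and $j$.
\item[(B)] For all large $k$, if $I$ and $J$ are disjoint intervals of length at least $\theta q_k$, both contained in an interval of length $R\le q_{k+1}/100$, then
$$
\PP\{\dist(\sigma_I,\sigma_J)\le\eta\}\le R^3e^{bq_k}\eta\quad\text{for all }\eta>0 .
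$$
\end{itemize}

\begin{theorem}\label{th_abstract}
Assume {\rm(A)} and {\rm(B)}. For almost every $(\omega,x)$, every polynomially bounded solution of $H(x)\psi=E\psi$ with $L(E)>b$ satisfies
$$
\limsup_{|n|\to\infty}\frac{\log|\psi(n)|}{|n|}\le-\min\{L(E)-b,\ (1-\theta)L(E)\}.
$$
Consequently, $H(x)$ is localized on $\{L>b\}$. Here $L$ is the Lyapunov exponent of $f_\omega$.
\end{theorem}

\subsection{Cluster estimates} We start with a standard form of spectral averaging.

\begin{lemma}\label{lemma_averaging}
Let $T$ be a Hermitian matrix, $W\ge0$ a matrix of rank $r$, and $\Delta$ a bounded interval. Then any two values of the function $s\mapsto\tr\chi_\Delta(T+sW)$ differ by at most $r$, and
$$
\int_\R\tr\bigl(W\chi_\Delta(T+sW)\bigr)\,ds\le r|\Delta| .
$$
\end{lemma}
\begin{proof}
The ordered eigenvalues $E_i(s)$ are nondecreasing, and $E_i(s')\le E_{i+r}(s)$ for all $s,s'$. So the number of eigenvalues below a given level is nonincreasing in $s$ and changes by at most $r$. This gives the first claim. By first order perturbation theory, the integrand equals $\sum_iE_i'(s)\chi_\Delta(E_i(s))$ for almost every $s$. The integral is therefore $\sum_i|\Delta\cap E_i(\R)|$, and no point is interior to more than $r$ of the intervals $E_i(\R)$.
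\end{proof}

The next proof uses the method of Combes, Germinet and Klein \cite{CGK}, which was applied to higher rank perturbations by Hislop and Krishna \cite{HK}. It is important for us that $a$ enters only to the first power.

\begin{lemma}\label{lemma_cluster}
Fix $p$, and let $f$ be $a$-diffuse along every $\varphi_{p,j}$. Suppose that every arc of length $2^{1-p}$ contains at most $K$ of the points $n\alpha$, $n\in\Lambda$. Then
$$
\EE\bigl[(\cN(\Lambda,\eta)-K)_+^2\bigr]\le16|\Lambda|^2\eta/a .
$$
\end{lemma}
\begin{proof}
We prove the bound for each fixed $x$. Let $W_j$ be multiplication by $\varphi_{p,j}(x+n\alpha)$ on $\ell^2(\Lambda)$, and let $r_j$ be its rank. Then $\sum_jW_j=1$, $r_j\le K$, and $\sum_jr_j\le2|\Lambda|$. For an interval $\Delta$, put $X_\Delta=\tr\chi_\Delta(H_\Lambda)$.

For a given $j$, write $H_\Lambda=T+\xi W_j$ with $\xi$ independent of $T$, and let $Y=\min_s\tr\chi_\Delta(T+sW_j)$. By Lemma \ref{lemma_averaging}, $(X_\Delta-K)_+\le Y\le X_\Delta$. Since $Y$ depends only on $T$, we can integrate in $\xi$ first and obtain
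$$
\EE\bigl[\tr(W_j\chi_\Delta(H_\Lambda))\,(X_\Delta-K)_+\bigr]\le\frac{r_j|\Delta|}a\,\EE Y\le\frac{r_j|\Delta|}a\,\EE X_\Delta .
$$
Summation in $j$ gives $\EE[X_\Delta(X_\Delta-K)_+]\le2|\Lambda||\Delta|a^{-1}\EE X_\Delta$. Now sum over $\Delta=[2i\eta,(2i+4)\eta)$, $i\in\Z$. Every closed interval of length $2\eta$ lies in one of these, and $\sum_\Delta X_\Delta=2|\Lambda|$.
\end{proof}

The next lemma carries an estimate from one length to all larger lengths.

\begin{lemma}\label{lemma_transfer}
Let $\ell_i\in\N$ and $K_i,\eta_i,\ep_i>0$ satisfy $\sum_i\ep_i<\infty$ and
$$
\EE\bigl(\cN([0,\ell_i),\eta_i)-K_i\bigr)_+\le4\ep_i^2\ell_i .
$$
Then almost surely, for all large $i$, all $N\in\N$, and all intervals $I\subset[-N,N]$,
$$
\cN(I,\eta_i)\le(K_i+2)\bigl(|I|/\ell_i+4\bigr)+3\ep_i(N+\ell_i).
$$
\end{lemma}
\begin{proof}
We drop the index $i$. The sequence $Y_s:=\ell^{-1}(\cN([s,s+\ell),\eta)-K)_+$, $s\in\Z$, is stationary. By the maximal ergodic inequality,
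$$
\PP\Bigl\{\sup_{R\ge0}\frac1{2R+1}\sum_{|s|\le R}Y_s>\ep\Bigr\}\le\frac{2\,\EE Y_0}{\ep}\le8\ep .
$$
By Borel--Cantelli, almost surely the supremum is at most $\ep$ for all large $i$.

Fix a residue class modulo $\ell$, and consider the blocks $[s,s+\ell)$, with $s$ in this class, that meet $I$. There are at most $|I|/\ell+2$ of them. Their union can be cut into these blocks, and $I$ is obtained from the union by at most two cuts. Hence
$$
\cN(I,\eta)\le4+\sum_s(K+2+\ell Y_s).
$$
After averaging over the residue class, the terms $\ell Y_s$ contribute at most $\sum_{|s|\le N+\ell}Y_s\le3\ep(N+\ell)$.
\end{proof}

\subsection{Almost sure bounds} Define $p(k)$ by $4q_k\le2^{p(k)}<8q_k$. By \eqref{eq_cf}, an arc of length $2^{1-p(k)}$ contains at most one of any $q_k$ consecutive points of an orbit. Put
$$
\eta_p:=2^{-8p}a_p,\qquad\zeta_k:=\eta_{p(k)},\qquad\tau_k(N):=N^{-10}e^{-bq_k}.
$$
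Condition (A) gives
\begin{equation}\label{eq_eta}
\sum_p2^{-p}\log(1/\eta_{p+1})<\infty,\qquad\log(1/\zeta_k)=o(q_k).
\end{equation}

\begin{prop}\label{prop_as}
Assume {\rm(A)} and {\rm(B)}. Almost surely, the following hold for all sufficiently large $p$ and $k$. Here $C$ is an absolute constant, and $I,J$ are arbitrary subintervals of $[-N,N]$.
\begin{enumerate}
\item[(P1)] $\cN(I,\eta_p)\le C2^{-p}N$ whenever $p\le p(k)$ and $N\ge q_k$.
\item[(P2)] $\cN(\Lambda,\zeta_k)\le1$ whenever $\Lambda\subset[-q_k^2,q_k^2]$ has diameter less than $q_k$.
\item[(P3)] $q_k\,\cN(I,\zeta_k)\le|I|+o(N)$, uniformly in $I$, as $k\to\infty$ and $N/q_k\to\infty$.
\item[(P4)] $\dist(\sigma_I,\sigma_J)>2\tau_k(N)$ whenever $q_k\le N\le q_{k+1}/300$ and $I,J$ are disjoint and of length at least $\theta q_k$.
\item[(P5)] $\cN(I,\tau_k(r^2))\le CN/r$ whenever $r\in\N$ and $q_k^2\le r^2\le N\le q_{k+1}/300$.
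\end{enumerate}
\end{prop}
\begin{proof}
With $K$ as in Lemma \ref{lemma_cluster}, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_first_moment}
\EE(\cN(\Lambda,\eta_p)-K)_+\le4\cdot2^{-4p}|\Lambda| .
\end{equation}

(P1) Let $\ell_p$ be the smallest denominator with $8\ell_p>2^p$. By \eqref{eq_cf}, an arc of length $2^{1-p}$ contains at most $4\cdot2^{-p}\ell_p+1\le12\cdot2^{-p}\ell_p=:K_p$ of any $\ell_p$ consecutive points of an orbit. By \eqref{eq_first_moment}, Lemma \ref{lemma_transfer} applies with $\ep_p=4^{-p}$. The claim follows because $K_p\ge1$, and $\ell_p\le q_k\le N$ when $p\le p(k)$.

(P2) There are $O(q_k^5)$ choices of $\Lambda$. By Lemma \ref{lemma_cluster} with $p=p(k)$ and $K=1$, each fails with probability at most $q_k^{-6}$. Apply Borel--Cantelli.

(P3) Fix $K\in\N$. Use \eqref{eq_first_moment} with $p=p(k)$, and Lemma \ref{lemma_transfer} with $\ell_k=Kq_k$, $K_k=K$, and $\ep_k=q_k^{-2}$. For large $k$ this gives
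$$
q_k\,\cN(I,\zeta_k)\le(1+2/K)|I|+4(K+2)q_k+3(N/q_k+K).
$$
The last two terms are $o(N)$, and $K$ is arbitrary.

(P4) Each $N$ corresponds to at most one $k$. There are $O(N^4)$ pairs $I,J$, and by (B) each fails with probability $O(N^{-7})$. Apply Borel--Cantelli in $N$.

(P5) Each admissible $r$ determines $k$. Cut $[0,r^2)$ into $r$ blocks of length $r$. By (B), outside an event of probability $2r^{-12}$ their spectra are pairwise more than $2\tau_k(r^2)$ apart. In that case a cluster involves only one block, so $\cN([0,r^2),\tau_k(r^2))\le r+2(r-1)$. Apply Lemma \ref{lemma_transfer} with $\ell_r=r^2$, $K_r=3r$, and $\ep_r=r^{-6}$.
\end{proof}

\section{Decay of generalized eigenfunctions and proof of Theorem \ref{th_abstract}}

This section is deterministic. Fix $(\omega,x)$ for which \eqref{eq_dos}, Lemma \ref{lemma_upper}, and Proposition \ref{prop_as} hold. Fix also $E$ with $L:=L(E)>b$, and a polynomially bounded solution $\psi\ne0$ of $H\psi=E\psi$. Put $\kappa_0:=\min\{L-b,(1-\theta)L\}$.

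\subsection{Lower bounds for determinants} We first show that only eigenvalues within $\zeta_k$ of $E$ can make $P_I$ atypically small.

\begin{lemma}\label{lemma_bulk}
As $k\to\infty$, uniformly in $N\ge q_k$ and in intervals $I\subset[-N,N]$,
$$
\sum_{E'\in\sigma_I}\log\max\{|E-E'|,\zeta_k\}\ge L|I|-o(N).
$$
\end{lemma}
\begin{proof}
Fix a large $p_0$. Apply \eqref{eq_dos} to the truncations from above of the function $\log\max\{|E-\cdot|,\eta_{p_0}\}$. By \eqref{eq_thouless}, the claimed bound holds with $\eta_{p_0}$ in place of $\zeta_k$. Replacing $\eta_{p_0}$ by $\zeta_k$ decreases the sum by
$$
\int_{\zeta_k}^{\eta_{p_0}}\#\{E'\in\sigma_I\colon|E-E'|\le\eta\}\,\frac{d\eta}\eta .
$$
Every $\eta\in(\zeta_k,\eta_{p_0}]$ lies in some $(\eta_{p+1},\eta_p]$ with $p_0\le p<p(k)$. By (P1), the integral is at most $CN\sum_{p\ge p_0}2^{-p}\log(1/\eta_{p+1})$. Let $p_0\to\infty$ and use \eqref{eq_eta}.
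\end{proof}

\begin{lemma}\label{lemma_long}
Let $k\to\infty$, $N/q_k\to\infty$, and $N/q_{k+1}\to0$. Uniformly in intervals $I\subset[-N,N]$ with $\dist(E,\sigma_I)>\tau_k(N)$,
$$
\log|P_I|\ge(L-b)|I|-o(N).
$$
\end{lemma}
\begin{proof}
The sum in Lemma \ref{lemma_bulk} exceeds $\log|P_I|$ by at most the integral of $\cN(I,\eta)\,d\eta/\eta$ over the set $\{\tau_k(N)\le\eta\le\zeta_k\}$. By (P3), the part with $\eta\ge\tau_k(q_k^2)$ contributes at most
$$
\cN(I,\zeta_k)\,(bq_k+20\log q_k)\le b|I|+o(N).
$$
In the remaining part, if there is one, substitute $\eta=\tau_k(y^2)$ with $q_k\le y\le\sqrt N$. By (P5) with $r=\lfloor y\rfloor$, we have $\cN(I,\eta)\le2CN/y$. This part therefore contributes at most $40CN\int_{q_k}^\infty y^{-2}\,dy=o(N)$.
\end{proof}

\subsection{Sites far from both neighboring denominators} Here we use the two-box alternative familiar from \cite{vDK}.

\begin{lemma}\label{lemma_far}
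If $k\to\infty$, $|n|/q_k\to\infty$, and $|n|/q_{k+1}\to0$, then
$$
\limsup\frac{\log|\psi(n)|}{|n|}\le-(L-b).
$$
\end{lemma}
\begin{proof}
Let $N=3|n|$, and call $I\subset[-N,N]$ \emph{resonant} if $\dist(E,\sigma_I)\le\tau_k(N)$. Note that $\log(1/\tau_k(N))=o(N)$. Suppose that none of the intervals
\begin{equation}\label{eq_three}
[m-\ell,m+\ell],\qquad[m-\ell,m-1],\qquad[m+1,m+\ell]
\end{equation}
is resonant. Then \eqref{eq_poisson2}, Lemma \ref{lemma_long}, and the polynomial bound on $\psi$ give
\begin{equation}\label{eq_decay}
|\psi(m)|\le e^{-(L-b)\ell+o(N)}.
\end{equation}
Fix a small $\ep>0$ and a site $m_0$ with $\psi(m_0)\ne0$. For large $|n|$, \eqref{eq_decay} is false with $m=m_0$ and $\ell=\lfloor\ep|n|\rfloor$, so one of the corresponding intervals \eqref{eq_three} is resonant. The intervals \eqref{eq_three} with $m=n$ and $\ell=\lfloor(1-2\ep)|n|\rfloor$ are disjoint from it, and all these intervals are longer than $q_k$. By (P4), none of the latter three is resonant. Thus \eqref{eq_decay} holds at $m=n$, and we let $\ep\to0$.
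\end{proof}

\subsection{Sites comparable to a denominator} On the scale $q_k$, the cost $e^{bq_k}$ of a single resonance is not negligible. As in the work of Jitomirskaya and Liu \cite{JL2}, one has to use decay at the full rate $L$ between resonant sites. We do this in a scaling limit. Let
$$
U_k(t):=\frac1{q_k}\log\|\Psi(\lfloor tq_k\rfloor)\|,\qquad t\in\R .
$$
By Lemma \ref{lemma_upper}, $|U_k(t)-U_k(t')|\le L|t-t'|+o(1)$ locally uniformly. Hence every subsequence of $U_k$ has a further subsequence that converges locally uniformly. Any limit $U$ is $L$-Lipschitz and has $U(0)=0$. Since $\psi$ is polynomially bounded, $U\le0$.

\begin{lemma}\label{lemma_near}
Every such limit satisfies $U(t)=-L|t|$ for $|t|\le1/2$. If $q_{k+1}/q_k\to\infty$ along the subsequence, then also $U(t)\le-\kappa_0|t|$ for all $t\in\R$.
\end{lemma}
\begin{proof}
\emph{Step 1: peaks produce eigenvalues.} For a real interval $Q=[t-s,t+s]$ with $0<s<1/2$, put
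$$
D(Q):=U(t)+Ls-\max\{U(t-s),U(t+s)\}.
$$
Write $q=q_k$ and $I=(qQ)\cap\Z$. By (P2), for large $k$ at most one eigenvalue of $H_I$ is within $\zeta_k$ of $E$. Lemma \ref{lemma_bulk}, with $N$ a fixed multiple of $q$, gives
$$
|P_I|\ge e^{2sLq-o(q)}\min\{1,\dist(E,\sigma_I)\}.
$$
On the other hand, \eqref{eq_poisson} at the sites $\lfloor tq\rfloor$ and $\lfloor tq\rfloor-1$, together with Lemma \ref{lemma_upper}, gives
$$
|P_I|\,e^{qU(t)}\le e^{sLq+o(q)}\,e^{q\max\{U(t-s),U(t+s)\}}.
$$
So if $D(Q)>0$, then $\dist(E,\sigma_I)\le e^{-qD(Q)+o(q)}$. For two disjoint intervals $Q,Q'$ of this kind we conclude the following.
\begin{enumerate}
\item[(i)] If $Q\cup Q'$ has diameter less than $1$, then $D(Q)$ and $D(Q')$ are not both positive. This follows from (P2) with $\Lambda=I\sqcup I'$, since $\zeta_k=e^{-o(q)}$.
\item[(ii)] If $q_{k+1}/q_k\to\infty$ and $Q,Q'$ are longer than $\theta$, then $D(Q)$ and $D(Q')$ do not both exceed $b$. This follows from (P4), with $N$ a fixed multiple of $q$.
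\end{enumerate}

\emph{Step 2: the shape of $U$.} Let $S$ be the set of points every neighborhood of which contains an interval $Q$ with $D(Q)>0$. By (i), distinct points of $S$ are at least $1$ apart.

If $t\notin S$, then $\max\{U(t-s),U(t+s)\}\ge U(t)+Ls$ for all small $s$. As $U$ is $L$-Lipschitz, it is then affine with slope $L$ on $[t,t+s]$, or affine with slope $-L$ on $[t-s,t]$. If $U$ has slope $L$ immediately to the left of $t$, only the first option is possible. Thus a segment of slope $L$ continues to the right until it meets $S$. Likewise, a segment of slope $-L$ continues to the left until it meets $S$. It follows that for each $t_*\in S$ there is $v\in[0,1]$ such that $U$ has slope $-L$ on $[t_*,t_*+v]$ and slope $L$ on $[t_*+v,t_*+1]$. A symmetric statement holds on $[t_*-1,t_*]$.

\emph{Step 3: dominant points.} For $0\le\kappa<L$, call $t_*$ \emph{$\kappa$-dominant} if
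$$
U(t)\le U(t_*)+\kappa|t-t_*|\quad\text{for all }t\in\R.
$$
Such a point lies in $S$, because $D([t_*-s,t_*+s])\ge(L-\kappa)s$. With $v$ as above, we have $L(1-2v)=U(t_*+1)-U(t_*)\le\kappa$. Arguing in the same way on the left, we obtain
\begin{equation}\label{eq_peak}
U(t_*\pm s)=U(t_*)-Ls\quad\text{for }0\le s\le s_\kappa:=\frac{L-\kappa}{2L}.
\end{equation}
The origin is $0$-dominant, which proves the first claim.

Now let $q_{k+1}/q_k\to\infty$ and $0<\kappa<\kappa_0$. Then $\theta<2s_\kappa<1$, and by \eqref{eq_peak} every $\kappa$-dominant point has $D([t_*-s_\kappa,t_*+s_\kappa])=L-\kappa>b$. For distinct $\kappa$-dominant points these intervals are disjoint. By (ii), the origin is therefore the only $\kappa$-dominant point.

Given $t_0$, the function $U(t)-\kappa|t-t_0|$ attains its maximum, since $U\le0$. By the triangle inequality any maximizer is $\kappa$-dominant, so it is the origin. Hence $U(t_0)\le-\kappa|t_0|$. Let $\kappa\uparrow\kappa_0$.
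\end{proof}

\begin{proof}[Proof of Theorem \ref{th_abstract}]
Take any sequence of sites with $|n|\to\infty$, and define $k$ by $q_k/2<|n|\le q_{k+1}/2$. After passing to a subsequence, one of the following holds:
\begin{enumerate}
\item[(a)] $n/q_{k+1}\to t$, where $0<|t|\le1/2$;
\item[(b)] $n/q_{k+1}\to0$ and $n/q_k\to t\in\R\setminus\{0\}$, so that $q_{k+1}/q_k\to\infty$;
\item[(c)] $n/q_{k+1}\to0$ and $|n|/q_k\to\infty$.
\end{enumerate}
In case (a), apply the first claim of Lemma \ref{lemma_near} to a limit of $U_{k+1}$. In case (b), apply the second claim to a limit of $U_k$. In case (c), apply Lemma \ref{lemma_far}. Each time, $\limsup|n|^{-1}\log|\psi(n)|\le-\kappa_0$ along a further subsequence. This proves the decay estimate.

The spectral measures are carried by the energies that admit a nonzero polynomially bounded solution \cite{Ber}. All such energies in $\{L>b\}$ are now eigenvalues, and localization follows.
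\end{proof}

\section{Random series and proofs of Theorems \ref{th_transition}--\ref{th_examples}}

\subsection{The transition in $C^\gamma$}\label{sub_series}
All coefficients $\omega_{p,j},\omega_k,\omega_k',\omega''_{k,j}$ below are independent and uniformly distributed on $[0,1]$. For summable $a_p\in(0,1]$, let
\begin{equation}\label{eq_series}
g^{a}:=\sum_{p\ge1}a_p\sum_{j=0}^{2^p-1}\omega_{p,j}\,\varphi_{p,j}.
\end{equation}
For finite $\gamma$, the $p$-th term has $C^\gamma$ norm at most $C_\gamma a_p2^{\gamma p}$. For any $f_0$, the function $f_0+g^a$ is $a_p$-diffuse along each $\varphi_{p,j}$. We have two ways of checking (B), one for rough and one for smooth functions.

\begin{lemma}\label{lemma_B}
Condition {\rm(B)} holds with $\theta=0$ in each of the following cases:
\begin{enumerate}
\item {\rm(A)} holds and $b>\limsup_kq_k^{-1}\log(1/a_{p(k+1)})$;
\item $f$ is $c_k$-diffuse along both $\cos2\pi q_kx$ and $\sin2\pi q_kx$, where $\log(1/c_k)=o(q_k)$, and $b>\beta(\alpha)$.
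\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Lemma \ref{lemma_cluster} to $\Lambda=I\sqcup J$ with $p=p(k+1)$ and $K=1$. The probability in (B) is at most $16R^2\eta/a_{p(k+1)}$.

(2) Fix $x$. As $n$ runs over $R\le q_{k+1}/100$ consecutive integers, the angle $2\pi q_k(x+n\alpha)$ moves in steps of size $2\pi\|q_k\alpha\|$ through an arc of length at most $2\pi/100$. On this arc, either the sine or the cosine has derivative at least $1/2$ in absolute value. Let $w(n)$ be the corresponding sequence of values, and let $\xi$ be the random coefficient of this mode. By \eqref{eq_cf}, $w$ is monotone with increments at least $1/q_{k+1}$ in absolute value.

As functions of $\xi$, the ordered eigenvalues of $H_I$ have slopes between $\min_Iw$ and $\max_Iw$, and similarly for $J$. The difference of an eigenvalue of $H_I$ and an eigenvalue of $H_J$ is therefore monotone in $\xi$, with slope at least $1/q_{k+1}$ in absolute value. Summing over the pairs of eigenvalues bounds the probability in (B) by $2R^2\eta\,q_{k+1}/c_k$.
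\end{proof}

\begin{proof}[Proof of Theorem \ref{th_transition}]
We choose a random function $g$ as follows.
\begin{itemize}
\item For $0<\gamma<1$, let $g=g^a$ with $a_p=p^{-2}2^{-\gamma p}$. Then
$$
\log(1/a_{p(k+1)})=(\gamma+o(1))\log q_{k+1}.
$$
\item For $\gamma=0$, let $g=g^a$, where $a_p$ is the largest of $p^{-2}$ and the numbers $1/q_k$ with $p(k+1)=p$. Then $\sum a_p<\infty$ and $\log(1/a_{p(k+1)})\le\log q_k$.
\item For $1\le\gamma\le\infty$, let $a_p=2^{-p^2}$ and
\begin{equation}\label{eq_smooth}
g(x)=g^a(x)+\sum_{k\ge1}e^{-\sqrt{q_k}}\bigl(\omega_k\cos2\pi q_kx+\omega_k'\sin2\pi q_kx\bigr).
\end{equation}
\end{itemize}
In each case the series converges in $C^\gamma$ uniformly in the coefficients, so the law $\mu$ of $g$ has compact support. The function $f_0+g$ satisfies (A). By Lemma \ref{lemma_B}, it satisfies (B) with $\theta=0$ and any $b>b_\gamma$. Theorem \ref{th_abstract}, applied to all rational $b>b_\gamma$, gives (1). Claim (2) follows from Theorem \ref{th_deloc}, since $\gamma(f_0+g)\ge\min\{\gamma(f_0),\gamma(g)\}$ and $\gamma(g)\ge\min(\gamma,1)$.

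Finally, consider the set of $f\in C^\gamma$ for which (P1)--(P5) hold for almost every $x$ and all rational $b>b_\gamma$. This set is Borel, its elements satisfy both conclusions, and each of its translates has full $\mu$-measure. This is the definition of prevalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_brown}]
Brownian paths are H\"older of every order below $1/2$, so Theorem \ref{th_deloc} gives the absence of eigenvalues. For localization, add an independent standard Gaussian constant to the bridge. This only shifts the energy. The resulting process has Cameron--Martin space $H^1(\T)$, with norm $\|h\|^2=h(0)^2+\int|h'|^2$.

For any nonzero $h$ in this space, the process decomposes as $\xi h+\tilde f$ with independent summands, where $\xi$ is Gaussian with variance $\|h\|^{-2}$. Since $\|\varphi_{p,j}\|\le C2^{p/2}$, condition (A) holds with $a_p=c2^{-p/2}$ for some $c>0$. Lemma \ref{lemma_B}(1) gives (B) for every $b>\beta(\alpha)/2$, and Theorem \ref{th_abstract} applies.
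\end{proof}

\subsection{Stability of the Lyapunov exponent} We cannot appeal to continuity of $L$ with respect to $f$ in our function classes. For random perturbations, Lemma \ref{lemma_cluster} provides a substitute. Recall that for $f=2\lambda\cos2\pi x$ with $\lambda>1$ one has $L\ge\log\lambda$ on $\R$ \cite{Her}, with equality on the spectrum \cite{BJ}.

\begin{prop}\label{prop_stable}
Let $\lambda>1$ and $\ep>0$. Let $g$ be a continuous random sampling function that satisfies {\rm(A)} and $|g|\le G$ for a constant $G>0$. With probability tending to $1$ as $t\downarrow0$, the Lyapunov exponent $L_t$ of $2\lambda\cos2\pi x+tg$ satisfies $|L_t-\log\lambda|<\ep$ on the spectrum $\Sigma_t$.
\end{prop}
\begin{proof}
Let $\nu_t$ be the density of states measure, and put
$$
L_{t,r}(E):=\int\log\max\{|E-E'|,r\}\,d\nu_t(E'),\qquad w_t(\eta):=\sup_E\nu_t\bigl((E-\eta,E+\eta)\bigr).
$$
The perturbation moves finite volume eigenvalues by at most $tG$. Hence
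\begin{equation}\label{eq_compare}
|L_{t,r}(E)-L_{0,r}(\tilde E)|\le\frac{tG+|E-\tilde E|}r,\qquad w_t(\eta)\le w_0(\eta+2tG).
\end{equation}

By Dini's theorem, $L_{0,r}\downarrow\log\lambda$ uniformly on $\Sigma_0$ as $r\downarrow0$. Fix $r$ with $L_{0,r}<\log\lambda+\ep/2$ on $\Sigma_0$. Every point of $\Sigma_t$ is within $tG$ of $\Sigma_0$, and $L_t\le L_{t,r}$. So \eqref{eq_compare} gives the upper bound for small $t$.

For the lower bound, fix $R>2G/\ep$ and take $r=Rt$. By \eqref{eq_thouless} and \eqref{eq_compare}, for every $E$,
$$
L_t(E)\ge L_{t,r}(E)-\int_0^rw_t(\eta)\frac{d\eta}\eta>\log\lambda-\frac\ep2-\int_0^Rw_t(ts)\frac{ds}s .
$$
It suffices to show that the expectation of the last integral tends to $0$. For fixed $s$ we have $\EE w_t(ts)\le w_0(ts+2tG)\to0$, since $\nu_0$ has no atoms.

To find a majorant, note that $w_t(\eta)\le\liminf_kq_k^{-1}\cN([0,q_k),\eta)$ for almost every $x$. Use Fatou's lemma and Lemma \ref{lemma_cluster}, with $a=ta_p$ and $K=12\cdot2^{-p}q_k$ as in the proof of (P1). This gives
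$$
\EE w_t(ts)\le12\cdot2^{-p}+4\cdot2^{-4p}\le16\cdot2^{-p}\quad\text{for }s\le\eta_p .
$$
By \eqref{eq_eta} and $w_t\le1$, we obtain a majorant independent of $t$ and integrable on $(0,R)$ with respect to $ds/s$. Dominated convergence completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th_examples}}
(1) We may assume that $\ep<\log\lambda-\gamma\beta(\alpha)$. Take $g$ from the proof of Theorem \ref{th_transition} and let $f=2\lambda\cos2\pi x+tg$. For small $t>0$ we have $\|tg\|_{C^\gamma}<\ep$, and $f$ satisfies (A) and (B) for every $b>\gamma\beta(\alpha)$. By Proposition \ref{prop_stable}, with positive probability $|L-\log\lambda|<\ep$ on the spectrum. The spectrum then lies in $\{L>\gamma\beta(\alpha)\}$, and Theorem \ref{th_abstract} applies.

\smallskip
(2) Write $\beta=\beta(\alpha)$, and assume that $\ep<\frac12\log\lambda$. We add rapid oscillations on sets that an orbit visits only a bounded number of times in every $q_k$ steps. Let $M\ge3$ be an integer to be chosen, let $D_k=\lceil q_k/M\rceil$, and put
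$$
Z_k:=\bigcup_{i=0}^{M-1}\ \bigcup_{e\in\{0,1\}}\bigl([0,3/q_k]+(iD_k+e)\alpha\bigr).
$$
Every orbit visits $[0,3/q_k]$ with gaps at most $q_k$. Hence any $D_k+1$ consecutive integers contain a pair $n,n+1$ such that $x+n\alpha$ and $x+(n+1)\alpha$ both lie in $Z_k$.

Let $\mathcal J_k$ be the set of $j$ for which $\varphi_{p(k+1),j}$ does not vanish identically on $Z_k$. With $g$ the smooth function \eqref{eq_smooth} and $0<t\le1$, define
$$
g_k:=q_k^{-2}\sum_{j\in\mathcal J_k}\omega''_{k,j}\,\varphi_{p(k+1),j},\qquad
f:=2\lambda\cos2\pi x+t\Bigl(g+\sum_{k\ge1}g_k\Bigr).
$$
Then $f$ is continuous and satisfies (A). Since $|g_k|\le q_k^{-2}$, there is a constant $\Gamma>1$, independent of $M$, $t$, and the coefficients, that bounds the norms of the one-step transfer matrices for $|E|\le2+\|f\|_\infty$.

\emph{Localization.} We check (B) with $\theta=1/2$. Fix $x$, and let $I,J,R$ be as in (B). Let $W_j$ be multiplication by $\varphi_{p(k+1),j}(x+n\alpha)$ on $\ell^2(I)$, and let $W=\sum_{j\in\mathcal J_k}W_j$. Then $W=1$ at the sites where $x+n\alpha\in Z_k$.

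A normalized eigenvector $u$ of $H_I$ has $|u(m)|^2\ge1/R$ at some site $m$. For large $k$ we have $|I|\ge D_k+1$, so $I$ contains a pair $n,n+1$ as above within distance $D_k$ of $m$. Transferring from this pair to $m$ gives $\langle u,Wu\rangle\ge R^{-1}\Gamma^{-2D_k}$. Consequently,
$$
\PP\{\dist(\sigma_I,\sigma_J)\le\eta\}\le R\,\Gamma^{2D_k}\sum_{j\in\mathcal J_k}\EE\sum_{E'\in\sigma_J}\tr\bigl(W_j\chi_{[E'-\eta,E'+\eta]}(H_I)\bigr).
$$
At most $2R$ of the $W_j$ are nonzero. Since $R\le q_{k+1}$, each of these has rank one, and its coefficient $\omega''_{k,j}$ does not affect $H_J$. Integrate in this coefficient using Lemma \ref{lemma_averaging}. The right hand side is then at most $4R^3\Gamma^{2D_k}q_k^2\eta/t$. Thus (B) holds for every $b>2M^{-1}\log\Gamma$.

Choose $M$ so large that $b=\frac12\log\lambda$ is allowed, and then choose $t$ by Proposition \ref{prop_stable}. With positive probability, $|L-\log\lambda|<\ep$ on the spectrum, and Theorem \ref{th_abstract} gives localization on $\R$ for almost every $x$.

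\emph{Regularity.} The function $g_k$ is supported on $2M$ arcs of length $4/q_k$. Its Lipschitz constant is at most $Cq_k^{-2}q_{k+1}\le C'q_k^{-2}e^{2\beta q_k}$. Given $\gamma<1$ and a small $\delta>0$, let
$$
Q=\frac{1-\gamma}{4\beta}\log\frac1\delta .
$$
The smooth part of $f$ and the terms with $q_k\le Q$ together change by $O(\delta^{(1+\gamma)/2})$ between $x$ and $x+\delta$, which is less than $\delta^\gamma$. The other terms vanish at both points, except on a set of measure at most $16M\sum_{q_k>Q}q_k^{-1}\le64M/Q$. This is the required bound on $\fm_f(\delta,\delta^\gamma)$.

Finally, by Borel--Cantelli, almost every $x$ is at distance at least $1/q_k$ from the support of $g_k$ for all large $k$. For such $x$ and $k$ we have $|g_k(y)-g_k(x)|\le q_k^{-1}|y-x|$ for all $y$. Since $\sum q_k^{-1}<\infty$, the series can be differentiated term by term at $x$. \qed

\end{document}
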